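\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage[british]{babel}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qp}{\overline{\Q}_p}
\newcommand{\Qur}{\Q_p^{\mathrm{ur}}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
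\newcommand{\rb}{\overline{\rho}}

\begin{document}

\title{Symplectic Galois representations with prescribed symmetries\\
and the inverse Galois problem for almost simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fix an even integer $n$ and an integer $d\ge1$. We prove that every group between $\PSp_n(\F_{\ell^d})$ and its automorphism group is a Galois group over $\Q$, for all $\ell$ in a set of primes of positive density. This set can be found inside any given Chebotarev set. For each of $\PSp_n(\F_{\ell^d})$ and $\PGSp_n(\F_{\ell^d})$, one ramified prime besides $\ell$ suffices. We also solve embedding problems over totally real fields whose kernel is a power of $\PSp_n(\F_{\ell^d})$.

The method is to construct automorphic Galois representations whose symmetries are prescribed at one auxiliary prime $p$, and to transport these symmetries to the primes $\ell$ that have the same Frobenius as $p$.
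\end{abstract}

\section{Introduction}

Throughout, $n\ge2$ is even, $d\geq1$, and $S_\ell=\PSp_n(\F_{\ell^d})$. For $\ell\ge5$ one has
\[
\Aut(S_\ell)=\PGSp_n(\F_{\ell^d})\rtimes\Gal(\F_{\ell^d}/\F_\ell),\qquad
\Aut(S_\ell)/S_\ell=O_d:=\{\pm1\}\times\Z/d.
\]
The first coordinate of $O_d$, which we call the \emph{sign}, is the square class of the multiplier. The second is the exponent of Frobenius. A \emph{Chebotarev set} is the set of primes that are unramified in a given finite Galois extension of $\Q$ and have a given Frobenius class there. Such a set has positive density. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\mathcal C$ be a Chebotarev set. There are a Chebotarev set $\mathcal L\subseteq\mathcal C$ and a finite set of primes $R$ such that, for all $\ell\in\mathcal L$, every group $G$ with
\[ \PSp_n(\F_{\ell^d})\subseteq G\subseteq\Aut(\PSp_n(\F_{\ell^d})) \]
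is the Galois group of an extension of $\Q$ unramified at all primes outside $R\cup\{\ell\}$.
\end{thm}

This includes the non-split extensions of $S_\ell$, the analogues of the Mathieu group $M_{10}$. By iteration, one set $\mathcal L$ serves any finite number of pairs $(n,d)$. When no field automorphisms are involved, we can also control the ramification.

\begin{thm}\label{thm:one}
Let $\mathcal C$ be a Chebotarev set, and let $\mathbf G$ be either one of $\PSp_n$ and $\PGSp_n$. There are a prime $q$ and a Chebotarev set $\mathcal L\subseteq\mathcal C$ such that, for all $\ell\in\mathcal L$, the group $\mathbf G(\F_{\ell^d})$ is the Galois group of an extension of $\Q$ that is tame at $q$ and unramified at all primes other than $q$ and $\ell$.
\end{thm}

The construction allows the quotient by $S_\ell$ to be prescribed as a field, and this leads to groups that are not almost simple. Recall that an extension of a group $H$ by $S_\ell^k$ is determined by its outer action $H\to O_d\wr\mathfrak S_k$.

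\begin{thm}\label{thm:emb}
Let $K/\Q$ be a totally real finite Galois extension with group $H$, and let $k\ge1$. For all $\ell$ in a suitable Chebotarev set the following holds. Let
\[1\to\PSp_n(\F_{\ell^d})^k\to G\to H\to1\]
be any extension; if $d$ is even, assume that its outer action takes values in $(\Z/d)\wr\mathfrak S_k$. Then $K$ lies in a Galois extension of $\Q$ with group $G$, compatibly with the map $G\to H$.
\end{thm}

Arias-de-Reyna, Dieulefait, Shin and Wiese \cite[Theorem 1.1]{ADSW} proved that, for a positive density of primes $\ell$, at least one of $\PSp_n(\F_{\ell^d})$ and $\PGSp_n(\F_{\ell^d})$ occurs over $\Q$, with two auxiliary ramified primes. Theorem~\ref{thm:one} contains that statement. For $n=2$, Dieulefait and Wiese \cite{DW} had obtained $\mathrm{PSL}_2(\F_{\ell^d})$ for all $d$ and $\PGL_2(\F_{\ell^d})$ for odd $d$, with two or three auxiliary primes. Khare, Larsen and Savin \cite{KLS} fix $\ell$ and obtain infinitely many $d$. Geometric methods reach small $d$ (see \cite{MM,Zy}), or ranks that are large compared with $\ell^d$ (see \cite{DR}). Statements like Theorem~\ref{thm:emb} are classically derived from GAR-realisations \cite[Chapter IV]{MM}, which are not known for general $(n,d)$.

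One expects Theorem~\ref{thm:main} to hold for all $\ell$. We do not prove this, nor even density one: the theorem says that the exceptions are nowhere dense with respect to Chebotarev sets, and gives no numerical bound for their density. We also do not remove the prime $q$ from Theorem~\ref{thm:one}. For $n=2$, Wiese \cite{Wi} has a density one result without auxiliary primes under Maeda's conjecture.

Local types give only lower bounds for the coefficient field of an automorphic form. To obtain a prescribed subgroup of $O_d$ we need exact information, and we get it at a single prime $p$. We start from an explicit representation of rank two with the desired symmetries and move it in a $p$-adic family. The family has only one member of each nearby weight, so the symmetries persist. We then take a symmetric power and deform again, until the image is Zariski dense in $\Sp_n$.

Several ingredients come from earlier work. Forcing roots of unity into coefficient fields by ramification, and distinguishing $\mathrm{PSL}_2$ from $\PGL_2$ by inner twists, go back to \cite{KLS,DW}. The deduction of uniqueness in families from multiplicity one is Chenevier's \cite[\S4]{Ch11}. Families through symmetric powers are studied in \cite{HT}, and generating a group by generic tori is an idea of Prasad and Rapinchuk \cite{PR}.

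Section~\ref{sec:seeds} describes the representations that we need, and Section~\ref{sec:existence} constructs them. Section~\ref{sec:systems} determines the residual images of their compatible systems. The three theorems are deduced in Section~\ref{sec:conclusion}.

\section{Automorphic Galois representations and their symmetries}\label{sec:seeds}

Fix a prime $p\geq7$ and an embedding $\overline\Q\subset\Qp$, and normalise $\val(p)=1$. Let $\sigma\in G_{\Q_p}$ be a lift of arithmetic Frobenius, and $\Q_{p^d}$ the unramified extension of $\Q_p$ of degree $d$. We write ${}^\sigma\rho$ for the result of applying $\sigma$ to the entries of $\rho$, and put $\rho^g(x)=\rho(gxg^{-1})$. The symbol $\Frob_v$ denotes a geometric Frobenius, and $\cyc$ has Hodge--Tate weight $-1$.

Let $E$ be a totally real or CM field. We call $\rho:G_E\to\GL_n(\Qp)$ \emph{automorphic} if it is attached to a regular algebraic, polarisable, cuspidal automorphic representation $\pi$ of $\GL_n(\A_E)$. We use the following facts.
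\begin{enumerate}[({A}1)]
\item The representation $\rho$ belongs to a compatible system $(\rho_\lambda)$ whose Frobenius polynomials have coefficients in a number field. At every finite place, including those above $p$, its Frobenius-semisimplified Weil--Deligne representation corresponds to the local component of $\pi$ and is pure \cite[Theorem 2.1.1]{BLGGT}, \cite{Car}.
\item If $E$ is totally real, $\rho_\lambda$ is irreducible, and $\rho^\vee\cong\rho\otimes\nu^{-1}$ with $\nu$ totally odd, then $\rho_\lambda$ is symplectic with multiplier $\nu$ \cite[Corollary 1.3]{BC}.
\item Automorphy is preserved by algebraic twists, by automorphisms of $E$, and by $G_{\Q_p}$ acting on coefficients \cite[Th\'eor\`eme 3.13]{Clo}. For polarised representations that remain irreducible, it is preserved by soluble base change and descent \cite[Lemma 2.2.2]{BLGGT}.
\end{enumerate}

Let $F$ be a totally real field and
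\[\omega=(\beta,\alpha):G_F\to O_d\]
a continuous homomorphism. Let $F'$ be the fixed field of $\ker\alpha$. \emph{We assume that $F'$ is totally real and that $p$ splits completely in $F'$.} Put $e=[F':F]$ and $d_0=d/e$, and let $\gamma$ be the generator of $\Gal(F'/F)$ with $\alpha(\gamma)=d_0$.

\begin{defi}\label{def:seed}
A \emph{seed} of rank $n$ for $\omega$ consists of a representation $\rho:G_{F'}\to\GL_n(\Qp)$, numbers $u=(u_{v,i})_{v\mid p,\,1\le i\le n}$ and finite order characters $\nu,\eta$ of $G_{F'}$, with the following properties.
\begin{enumerate}[(1)]
\item The representation $\rho$ is irreducible and automorphic, $\nu$ is totally odd, and $\rho^\vee\cong\rho\otimes\nu^{-1}$. The group $\rho(I_v)$ is finite for $v\nmid p$.
\item At each $v\mid p$, $\rho$ is crystalline, with Hodge--Tate weights $h_1<\dots<h_n$ independent of $v$. The crystalline Frobenius has the $n$ distinct eigenvalues $p^{h_i}u_{v,i}$. Moreover $u_{v,i}u_{v,n+1-i}=\nu(\Frob_v)$, and the \emph{slopes} satisfy
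\[ \val(u_{v,1}\cdots u_{v,i})<h_{i+1}-h_i\qquad(1\le i<n).\]
\item The values of $\tr\rho$, $u$, $\nu$ and $\eta$ lie in $\Qur$. The character $\eta$ is trivial on the decomposition groups above $p$, and
\[ {}^{\sigma^{d_0}}\rho\cong\rho^\gamma\otimes\eta,\qquad \sigma^{d_0}(u_{v,i})=u_{\gamma v,i},\qquad {}^{\sigma^{d_0}}\nu=\nu^\gamma\eta^2.\]
\item If $g\in G_F$ lifts $\gamma$ and $\xi^2=\nu(g^e)$, then $\eta(g^e)\,\xi=\beta(g)\,\sigma^{d_0}(\xi)$.
\item For some $x\in G_{F'}$, the trace of $\Ad\rho(x)$ on $\mathfrak{sp}_n$ generates $\Q_{p^d}$ over $\Q_p$.
\end{enumerate}
The seed is \emph{dense} if the Zariski closure of the image of $\rho$ contains $\Sp_n$.
\end{defi}

By (A2), $\rho$ takes values in $\GSp_n$, so (5) makes sense. Put $b(x)=\tr\rho(x)/\sqrt{\nu(x)}$, which is defined up to sign. For $g$ lifting $\gamma$, conditions (3) and (4) give
\begin{equation}\label{eq:b}
\sigma^{d_0}(b(x))=\pm\, b(gxg^{-1}),\qquad \sigma^{d_0}(b(g^e))=\beta(g)\,b(g^e).
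\end{equation}
Applying (3) $e$ times shows that ${}^{\sigma^d}\rho$ is a twist of $\rho$ by a product of conjugates of $\eta$. It also shows that the $u_{v,i}$ and all traces of $\Ad\rho$ lie in $\Q_{p^d}$.

\begin{lem}\label{lem:rank}
Over an algebraically closed field of characteristic $\neq2$, a closed connected irreducible subgroup of $\Sp_n$ that contains a maximal torus of $\Sp_n$ is the whole group.
\end{lem}

\begin{proof}
The subgroup is reductive, so it is generated by the torus and the root groups of a set $\Psi$ of roots. The roots of $\Sp_n$ are exactly the differences of distinct weights of the standard representation. Draw an arrow from a weight $a$ to a weight $a'$ if $a'-a\in\Psi$. By irreducibility, any weight can be reached from any other. The non-zero structure constants are $\pm1$ and $\pm2$, so two consecutive arrows with distinct ends compose to an arrow. Hence $\Psi$ contains every root.
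\end{proof}

\begin{lem}\label{lem:open}
For a dense seed there is an open normal subgroup $\Delta\subseteq\ker\nu$ of $G_{F'}$ such that $\rho(\Delta)$ is conjugate to an open subgroup of $\Sp_n(\Q_{p^d})$.
\end{lem}

\begin{proof}
Let $\Delta_1$ be the common kernel of the conjugates of $\eta$. It contains the decomposition groups above $p$. On $\Delta_1$ the representation $\rho$ is irreducible with traces in $\Q_{p^d}$, so its image spans a central simple algebra over that field. Let $V$ be the simple module of this algebra, and let the division algebra $D$ of its endomorphisms have degree $\delta$. Then $V\otimes\Qp\cong\rho^{\oplus\delta}$. For $v\mid p$, the eigenspace of Frobenius on $D_{\mathrm{cris}}(V)$ for the eigenvalue $p^{h_1}u_{v,1}\in\Q_{p^d}$ is a $D$-module of dimension $\delta$ over $\Q_{p^d}$. Thus $\delta^2\mid\delta$ and $\delta=1$. With $\Delta=\Delta_1\cap\ker\nu$ we may therefore assume that $\rho(\Delta)\subset\Sp_n(\Q_{p^d})$.

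The rest is a standard argument (compare \cite{Pi}). Let $\mathfrak h$ be the Lie algebra over $\Q_p$ of $\rho(\Delta)$. By density it spans $\mathfrak{sp}_n$ over $\Qp$, and so does each of its non-zero ideals. Hence $\mathfrak h$ is simple, and it is a form of $\mathfrak{sp}_n$ over its centroid, which is a subfield of $\Q_{p^d}$. Every $\Ad\rho(x)$ preserves this form, so by (5) the centroid is $\Q_{p^d}$. Therefore $\mathfrak h=\mathfrak{sp}_n(\Q_{p^d})$.
\end{proof}

We record one more computation. Let $k/k_0$ be a cyclic extension of degree $e$ with generator $\varphi$. For $y\in\GSp_n(k)$ put $Ny=y\,\varphi(y)\cdots\varphi^{e-1}(y)$. Then
\begin{equation}\label{eq:norm}
(y\varphi)^e=Ny,\qquad y\,\varphi(Ny)\,y^{-1}=Ny.
\end{equation}
So $\tr Ny\in k_0$, and the multiplier of $Ny$ is the norm of the multiplier of $y$. For finite fields, and for units in unramified $p$-adic fields, an element is a square in $k$ if and only if its norm is a square in $k_0$.

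\section{Existence of automorphic representations with prescribed symmetries}\label{sec:existence}

The distance between two representations means the supremum of the differences of their traces. For pairs $(\rho,u)$ we also take the differences of the $u_{v,i}$ into account. Limits refer to this distance. Irreducibility is an open condition, because it can be tested on the Gram matrix of the trace form at $n^2$ group elements.

\subsection{Deformation of seeds}

\begin{lem}\label{lem:extend}
Let $\Gamma'$ be an open normal subgroup of a profinite group $\Gamma$, and let $\rho_0:\Gamma\to\GL_n(\Qp)$ be irreducible on $\Gamma'$. Let $\rho_j$ be representations of $\Gamma'$ converging to $\rho_0|_{\Gamma'}$, with $\det\rho_j=\det\rho_0$ and $\rho_j^g\cong\rho_j$ for all $g\in\Gamma$. Then, for large $j$, they have extensions to $\Gamma$ that converge to $\rho_0$. Two extensions of $\rho_j$ that are sufficiently close to $\rho_0$ are isomorphic.
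\end{lem}

\begin{proof}
Choose $x,y_i,z_i\in\Qp[\Gamma']$ which $\rho_0$ maps to the matrix units $E_{11},E_{i1},E_{1i}$. For large $j$, $\rho_j(x)$ has one eigenvalue near $1$. Its spectral projector $P_j$ has rank one and is a polynomial in $\rho_j(x)$ with convergent coefficients. The matrices
\[B_j(g)=\bigl(\tr P_j\rho_j(z_igy_k)\bigr)_{i,k}\]
converge uniformly to $\rho_0(g)$, and $B_j(1)^{-1}B_j$ is conjugate to $\rho_j$. So we may assume that the matrices $\rho_j(g)$ themselves converge uniformly.

Let $g$ run through representatives of $\Gamma/\Gamma'$. The automorphism $\rho_j(x)\mapsto\rho_j(gxg^{-1})$ of the matrix algebra converges to conjugation by $\rho_0(g)$. It is therefore conjugation by matrices $A_j(g)\to\rho_0(g)$, which we scale so that $\det A_j(g)=\det\rho_0(g)$. Put $A_j(xg)=\rho_j(x)A_j(g)$ for $x\in\Gamma'$. Then $A_j$ is multiplicative up to $n$-th roots of unity that tend to $1$, so it is a homomorphism for large $j$.

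Two extensions differ by a character of $\Gamma/\Gamma'$. No non-trivial such character fixes $\rho_0$, and the last assertion follows.
\end{proof}

\begin{prop}\label{prop:deform}
Let $(\rho_0,u_0)$ be a seed with weights $h^0$. Let $h^j\in\Z^n$, for $j\geq1$, satisfy
\[h^j_i+h^j_{n+1-i}=0,\qquad h^j\equiv h^0\bmod (p-1)p^j,\qquad h^j_{i+1}-h^j_i\to\infty.\]
Then, for large $j$, there are seeds $(\rho_j,u_j)$ for the same $\omega$, with weights $h^j$ and the same $\nu$ and $\eta$, which converge to $(\rho_0,u_0)$. They satisfy $\rho_j|_{I_v}\cong\rho_0|_{I_v}$ for all $v\nmid p$.
\end{prop}

\begin{proof}
\emph{Step 1: a unitary group.} Let $\Sigma$ be a non-empty finite set of primes, not containing $p$, such that $F'/\Q$ and $\rho_0$ are unramified outside $\Sigma\cup\{p\}$. Choose distinct primes $a,a'\equiv-1$ modulo $8p\prod_{q\in\Sigma}q$, and put
\[L=F'(\sqrt{-a},\sqrt{-a'}),\qquad L^+=F'(\sqrt{aa'}).\]
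The CM extension $L/L^+$ is unramified at all finite places, and the places above $\Sigma\cup\{p\}$ split completely in $L/F'$. Every non-trivial subextension of $L/F'$ ramifies above $aa'$, so $\rho_0|_{G_L}$ is irreducible. Let $c$ be the complex conjugation of $L$.

There is an algebraic Hecke character $\psi$ of $L$, unramified outside $\Sigma$, with $\psi\psi^c=\nu^{-1}\cyc^{1-n}$. Indeed, regard the right-hand side as a Hecke character of $L^+$. Since $\nu$ is totally odd and $n$ is even, its archimedean part extends to an algebraic character of $L_\infty^\times$. Take a $c$-stable open subgroup $U\subset\widehat{\mathcal O}_L^\times$ that is maximal outside $\Sigma$ and sufficiently small at $\Sigma$. If $x\in L^\times$ lies in $\A_{L^+}^\times L_\infty^\times U$, then $x/x^c$ is a root of unity in $U$, whence $x\in L^+$. The two characters and the trivial character of $L^\times U$ are therefore compatible, and we let $\psi$ be a common extension.

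Let $\mathcal G/L^+$ be the unitary group of the form $\sum_{i=1}^n x_ix_i^c$. It is compact at infinity and unramified at all finite places. Labesse's results \cite[Corollaire 5.3, Th\'eor\`emes 5.4, 5.9]{La} (see also \cite[Theorem 2.2]{Gu}) give the following, for representations that are spherical at the inert places. Every automorphic representation of $\mathcal G$ has a base change to $\GL_n(\A_L)$ and an associated Galois representation. The base change is cuspidal if the Galois representation is irreducible. Conversely, every regular algebraic conjugate self-dual cuspidal representation, unramified at the inert places, is the base change of exactly one such representation of $\mathcal G$, and this has multiplicity one. We label representations of $\mathcal G$ by the $\rho$ for which $\rho\otimes\psi$ is the associated Galois representation.

For each place of $L^+$ above $\Sigma\cup\{p\}$ choose a place $w$ of $L$ above it. We take Iwahori level above $p$. Above $\Sigma$ we take the level of the new vector for the conductor of $\rho_0\otimes\psi$ at $w$; a generic representation with this conductor has exactly one fixed line \cite{JPSS}. Elsewhere we take hyperspecial level.

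\smallskip
\emph{Step 2: a family of rank one.} Consider overconvergent $p$-adic forms on $\mathcal G$ of this level, in the weights corresponding to tuples $h$. They carry the spherical Hecke operators at the split good places and the normalised operators $U_{w,i}$, for the chosen $w\mid p$. All eigenvalues are integral. On classical forms, $U_{w,i}$ has eigenvalue $u_{w,1}\cdots u_{w,i}$ times a fixed unit coming from $\psi$, where $(p^{h_i}u_{w,i})_i$ is an ordering of the Frobenius eigenvalues. For an unramified generic local component with distinct eigenvalues, each ordering occurs exactly once. We use two standard results.
\begin{itemize}
\item The forms on which $\prod U_{w,i}$ has slope at most a given bound are the fibres of a finite free Hecke module $X$ over a small polydisc $W$ around $h^0$ in weight space \cite{Ch04,Lo}.
\item In a dominant integral weight, a generalised eigenspace that satisfies the inequalities of Definition~\ref{def:seed}(2) for all $w$ and $i$ consists of classical forms. This is the criterion of non-critical slope \cite[Theorem 4.4.5]{Em}; see also \cite{Lo} and \cite[\S4]{Ch11}.
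\end{itemize}
By the second result and Step 1, the generalised eigenspace of $(\rho_0|_{G_L},u_0)$ in the fibre $X_{h^0}$ has dimension one. After extending scalars and shrinking $W$, we get a decomposition $X=X'\oplus X''$ of Hecke modules. Here $X'$ has rank one, and the eigensystems in $X''$ stay at a positive distance from that of $(\rho_0,u_0)$. The eigenvalues on $X'$ are analytic functions on $W$ bounded by $1$, so they are uniformly continuous, uniformly in the operator.

For large $j$ the slopes on $X'_{h^j}$ equal those of $u_0$, so this fibre is classical. Let $(\rho_j,u_j)$ be the corresponding pair over $L$. By Chebotarev's theorem it converges to $(\rho_0|_{G_L},u_0)$. In particular $\rho_j$ is irreducible, and hence automorphic. At $w\mid p$ the valuations of the Frobenius eigenvalues eventually differ by more than $1$. So the local component is unramified and $\rho_j$ is crystalline.

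Let $w$ lie above $\Sigma$. By purity, no two eigenvalues of $\rho_0(\Frob_w)$ have ratio $\mathrm Nw$. The same then holds for $\rho_j$, so its monodromy operator vanishes and $\rho_j(I_w)$ is finite. Roots of unity are $p$-adically discrete, so $\rho_j|_{I_w}\cong\rho_0|_{I_w}$ for large $j$.

\smallskip
\emph{Step 3: symmetries.} Let $\mathcal A(h)$ be the set of isomorphism classes of pairs $(\rho,u)$ over $L$ such that
\begin{itemize}
\item $\rho$ is irreducible and automorphic, and $\rho^c\cong\rho^\vee\otimes\nu$;
\item $\rho|_{I_w}\cong\rho_0|_{I_w}$ for all $w\nmid p$;
\item at each $w\mid p$, $\rho$ is crystalline with weights $h$ and Frobenius eigenvalues $p^{h_i}u_{w,i}$, where $u_{w,i}u_{w^c,n+1-i}=\nu(\Frob_w)$.
\end{itemize}
Every such pair gives an eigenform on $\mathcal G$ of our level. By Step 2 there is thus a fixed ball around $(\rho_0|_{G_L},u_0)$ in which, for large $j$, the only element of $\mathcal A(h^j)$ is $(\rho_j,u_j)$.

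Fix a lift $g\in G_F$ of $\gamma$. Consider the following operations, acting on $u$ in the evident way: conjugation by $G_{F'}$, the inertia subgroup of $G_{\Q_p}$ acting on coefficients, and
\[\rho\longmapsto\bigl({}^{\sigma^{d_0}}\rho\otimes\eta^{-1}\bigr)^{g^{-1}}.\]
By (A3) and Definition~\ref{def:seed}(3), each of them preserves $\mathcal A(h)$ and fixes $(\rho_0|_{G_L},u_0)$. Each is an isometry. Hence each fixes $(\rho_j,u_j)$.

\smallskip
\emph{Step 4: descent.} We now have $\rho_j\cong\rho_j^c\cong\rho_j^\vee\otimes\nu$. So $\det\rho_j/\det\rho_0$ has order at most two, and it is trivial for large $j$. By Lemma~\ref{lem:extend}, $\rho_j$ has a unique extension to $G_{F'}$ close to $\rho_0$. By uniqueness, this extension is fixed by the operations above and by $\rho\mapsto\rho^\vee\otimes\nu$. It is automorphic by (A3). The inertia groups above $aa'$ have finite image with traces close to $n$, so they act trivially. This proves (1)--(3) of Definition~\ref{def:seed}. Condition (4) involves only $\nu$ and $\eta$. Condition (5) persists because the generators of $\Q_{p^d}$ form an open set.
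\end{proof}

\subsection{Seeds of rank two from complex multiplication}\label{sub:CM}

Put $m=p^d-(-1)^d$, and let $m'$ be the odd part of $m$. We call $p$ \emph{suitable} if $p\equiv1\bmod4$ and $m'>p^{d-1}+1$. A Chebotarev set of primes $\equiv1\bmod 4$ always contains suitable primes. Indeed, on a Chebotarev subset the $2$-adic valuation of $p-1$ is constant; then $m/m'$ is constant too, and every large $p$ will do.

Let $p$ be suitable. Choose a prime $r>3$, $r\equiv3\bmod4$, such that $p$ is inert in $M=\Q(\sqrt{-r})$. Let $h_0$ be the class number of $M$. Define an unramified Hecke character by $\psi_0(\mathfrak a)=z/\bar z$, where $\mathfrak a^{h_0}=(z)$. Its $p$-adic avatar acts by multiplication on $\mathcal O_M\otimes\Z_p$. Letting complex conjugation act naturally, we obtain
\[\rho_M:G_\Q\to\GL_2(\Z_p),\]
a model of the representation induced from $\psi_0$. Its determinant is the quadratic character of $M$. It is crystalline at $p$, with weights $\pm h_0$ and Frobenius eigenvalues $\pm1$.

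Let $\widetilde T\subset\GL_2$ be the torus over $\Z_p$ defined by $\mathcal O_M\otimes\Z_p$, and $T$ its image in $\PGL_2$. Let $A\cong T(\F_{p^d})$ be the group of points of $T(\Z_{p^d})$ of finite order prime to $p$. It is cyclic of order $m$, and the square class of the determinant identifies $A/A^2$ with $\{\pm1\}$. Let $A'$ be its subgroup of order $m'$. We make $g\in G_F$ act on $A$ by conjugation with $\rho_M(g)\sigma^{\alpha(g)}$. This action factors through $\Gal(F'M/F)$.

\begin{prop}\label{prop:CM}
Suppose that $\kappa\in H^1(F,A)$ maps to $\beta\in H^1(F,A/A^2)$ and is trivial at the places above $p$. Suppose also that $\kappa(I_{v_0})\supseteq A'$ for some place $v_0\nmid p$ of $F$ that splits completely in $F'M$. Then there are dense seeds $\rho$ of rank two for $\omega$, with slopes $h_0$ and arbitrarily large weights. At places $v\nmid pr$ of $F'$, the projective image of $\rho(I_v)$ is isomorphic to $\kappa(I_v)$.
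\end{prop}

\begin{proof}
Choose a cocycle representing $\kappa$ and put $y_g=\kappa(g)\rho_M(g)\in\PGL_2(\Z_{p^d})$. Then
\[\Theta(g)=y_g\,\sigma^{\alpha(g)}\]
is a homomorphism from $G_F$ to $\PGL_2(\Z_{p^d})\rtimes\Z/d$. Since $-1$ is a square in $\Z_p$, the square class of $\det y_g$ is $\beta(g)$. Let $\tilde y_g\in\GL_2(\Z_{p^d})$ lift $y_g$.

By Tate's theorem $H^2(G_{F'},\Q/\Z)=0$ \cite[\S6.5]{Se}. So $\kappa|_{G_{F'}}$ lifts to a cocycle $\tilde\kappa$ with values in the prime-to-$p$ torsion of $\widetilde T(\Qur)$. The representation $\rho_0=\tilde\kappa\rho_M$ of $G_{F'}$ lifts $\Theta$. It is induced from a finite order twist of $\psi_0$ on the CM field $F'M$. Hence it satisfies (1) of Definition~\ref{def:seed}, with $\nu=\det\rho_0$.

We next normalise $\rho_0$ above $p$. For each place $v\mid p$ of $F$ fix a decomposition group $D_v\subset G_{F'}$. By hypothesis there is $a_v\in A$ with $\Theta=a_v\rho_Ma_v^{-1}$ on $D_v$. For $g\in G_F$ let $Y_g$ be a lift of $y_g\sigma^{\alpha(g)}(a_v)$. We require that
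\begin{equation}\label{eq:local}
\rho_0(gxg^{-1})=Y_g\,\rho_M(x)\,Y_g^{-1}\qquad(x\in D_v).
\end{equation}
The two sides have the same projectivisation, so they differ by a character, whose order is finite and prime to $p$. The condition depends only on $v$ and the coset $G_{F'}g$, that is, on a place of $F'$. Finitely many local characters of finite order come from a global one, so a twist of $\rho_0$ satisfies \eqref{eq:local} everywhere. Order the Frobenius eigenvalues as $(1,-1)$ at every place. The slope is $h_0<2h_0$, so (2) holds.

For $g$ lifting $\gamma$, define the character $\eta$ by
\[\tilde y_g\,\sigma^{d_0}(\rho_0(x))\,\tilde y_g^{-1}=\eta(x)\,\rho_0(gxg^{-1}).\]
It does not depend on $g$. Since $Y_{gg'}$ is proportional to $\tilde y_g\sigma^{d_0}(Y_{g'})$, equation \eqref{eq:local} shows that $\eta$ is trivial above $p$. This gives (3).

For (4), write $\rho_0(g^e)=\mu\cdot N\tilde y_g$ with $\mu$ a scalar, the norm being taken for $\varphi=\sigma^{d_0}$. By \eqref{eq:norm} we have $\eta(g^e)=\varphi(\mu)/\mu$. Let $z$ be a square root of $\det N\tilde y_g$, so that $\xi=\mu z$. Then $\eta(g^e)\xi/\varphi(\xi)=z/\varphi(z)=\beta(g)$.

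For (5), take $x\in I_{v_0}$ such that $\kappa(x)$ generates $A'$. The adjoint trace of $\rho_0(x)$ is $1+\zeta+\zeta^{-1}$, with $\zeta$ of order $m'$. It lies in $\Q_{p^d}$, and in no smaller field because $m'\nmid p^i\pm1$ for $0<i<d$.

Thus $\rho_0$ is a seed. Proposition~\ref{prop:deform} gives seeds $\rho$ with weights $\pm h$, $h>h_0$, and slopes $h_0$. Suppose that $\rho$ is not dense. Being irreducible with distinct weights, it is then induced from a quadratic extension. At a place above $p$ it is therefore either a sum of two characters, and has slope $0$ or $2h$, or isomorphic to its unramified quadratic twist, and has slope $h$. This contradicts $0<h_0<h$.
\end{proof}

The classes $\kappa$ will be supplied by a lemma of Grunwald--Wang type.

\begin{lem}\label{lem:GW}
Let $B$ be a finite $G_F$-module that is cyclic as a group, and let $P$ be a finite set of places. Assume that $|B|$ is odd, or that $F=\Q$, $B$ is unramified at $2$ and $2\notin P$. Then $H^2(F,B)\to\prod_vH^2(F_v,B)$ is injective, and $H^1(F,B)\to\prod_{v\in P}H^1(F_v,B)$ is surjective.
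\end{lem}

\begin{proof}
We may assume that $|B|$ is a prime power. By Poitou--Tate duality \cite[(8.6.7), (9.2.2)]{NSW}, it suffices to show that a class in $H^1(F,B^*)$ vanishes if it is trivial at all places outside $P$; here $B^*$ is the Cartier dual. By Chebotarev's theorem such a class is inflated from the image $\Gamma$ of $G_F$ in $\Aut(B^*)$. It therefore vanishes as soon as some decomposition group outside $P$ surjects onto $\Gamma$. If $|B|$ is odd, then $\Gamma$ is cyclic and a Frobenius element will do. Otherwise the inertia group at $2$ surjects onto $\Aut(B^*)$.
\end{proof}

\subsection{Seeds of rank two from Eisenstein series}

\begin{prop}\label{prop:Eis}
Let $F=\Q$ and $\alpha=0$. For every $p\geq7$ there is a dense seed of rank two with $\beta=1$, and there is one with $\beta\ne1$. Each has slope $0$ and, away from $p$, ramifies at a single prime $q$, where it is tame.
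\end{prop}

\begin{proof}
Let $\epsilon=\pm1$ satisfy $p^d\equiv\epsilon\bmod4$. Put $s=(p^d-\epsilon)/2$ in the first case and $s=p^d-\epsilon$ in the second. Then $s$ is even and $s>p^{d-1}+1$. The extension $\Q(\zeta_s,p^{1/s})/\Q(\zeta_s)$ is totally ramified above $p$, so it does not contain $\zeta_{2s}$. Choose a prime $q\not\equiv1\bmod 2s$ that splits completely in $\Q(\zeta_s,p^{1/s})$. A Dirichlet character $\phi$ of conductor $q$ and order $s$ is then odd and satisfies $\phi(p)=1$.

Under these conditions, Betina, Dimitrov and Pozzi \cite[Theorem A(i)]{BDP} prove that the $p$-stabilisation of the weight one Eisenstein series $E_1(\mathbf 1,\phi)$ lies on the cuspidal eigencurve of tame level $q$, and that this curve is \'etale over weight space there. Combine this with Hida's classicality theorem. For $k>2$ with $k\equiv1\bmod(p-1)p^j$ and $j$ large, we get a unique $p$-ordinary newform $f_k$ of weight $k$, level $q$ and character $\phi$ whose eigenvalues are close to the Eisenstein ones, namely $1+\phi(v)$ for $T_v$ and $1$ for $U_p$.

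The inertia subgroup of $G_{\Q_p}$ fixes $\phi$, so by uniqueness it fixes $f_k$. Put $\eta=\phi^{(\epsilon-1)/2}$. We have ${}^{\sigma^d}\phi=\phi^\epsilon$. The newform attached to ${}^{\sigma^d}f_k\otimes\eta^{-1}$ again has level $q$ and character $\phi$, and is equally close to the Eisenstein series. Hence it equals $f_k$.

Let $\rho$ be the representation of $f_k$, twisted by a power of $\cyc$ so that its determinant is $\nu=\phi$. Order the Frobenius eigenvalues at $p$ by their valuations. We have $\rho|_{I_q}\cong1\oplus\phi$, and (1)--(3) hold. Condition (4) holds with $\beta(g)=\xi^{\epsilon-p^d}$, where $\xi^2=\phi(g)$. This character is trivial in the first case and equals $\phi^{s/2}$ in the second. A generator $x$ of tame inertia at $q$ has adjoint trace $1+\zeta_s+\zeta_s^{-1}$, which gives (5). Finally, if $f_k$ had complex multiplication, the quadratic field would ramify at $q$ and $\tr\rho(x)=1+\zeta_s$ would vanish. So the seed is dense.
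\end{proof}

\subsection{Application: seeds of arbitrary rank}

\begin{prop}\label{prop:rank}
Let $\rho$ be a dense seed of rank two for $\omega$, with weights $\pm h$ and slopes less than $h/n^2$. Then there is a dense seed $\rho'$ of rank $n$ for $\omega$ with $\rho'|_{I_v}\cong\Sym^{n-1}\rho|_{I_v}$ for all $v\nmid p$.
\end{prop}

\begin{proof}
By Newton and Thorne \cite{NT}, all symmetric powers of a Hilbert eigenform of regular weight without complex multiplication are automorphic and cuspidal. So $\rho_0=\Sym^{n-1}\rho$ is automorphic. Equip it with $\nu^{n-1}$, $\eta^{n-1}$ and the numbers $u_{v,1}^{n-i}u_{v,2}^{i-1}$. Its Frobenius eigenvalues have distinct valuations, and its slopes are $i(n-i)\val(u_{v,1})<2h$. Condition (4) is preserved because $n-1$ is odd. The adjoint trace of $\rho_0$ is a non-constant polynomial in $\tr\rho$ on $\ker\nu$, so Lemma~\ref{lem:open} for $\rho$ gives (5). Hence $\rho_0$ is a seed.

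There are finitely many conjugacy classes of connected semisimple subgroups of $\Sp_n$. The Lie algebras of the maximal tori of those of rank less than $n/2$ are conjugate into finitely many hyperplanes of the diagonal Cartan subalgebra, a set that we take to be stable under the Weyl group. Apply Proposition~\ref{prop:deform} with weights $h^j$ outside these hyperplanes.

Let $H\subseteq\Sp_n$ be the identity component of the Zariski closure of the image of $\rho_j$. By Sen's theorem \cite{Sen}, its Lie algebra contains, after extension of scalars, an element with eigenvalues $h^j_1,\dots,h^j_n$. So the restriction of $\rho_j$ to $H$ is multiplicity free, and each of its constituents is stable under all the $\rho_j(x)^{n!}$. The matrices $\rho_0(x)^{n!}$ span the full matrix algebra, and hence so do the $\rho_j(x)^{n!}$ for large $j$. Thus $H$ is irreducible, and in particular semisimple. By the choice of $h^j$ it has rank $n/2$. Lemma~\ref{lem:rank} gives $H=\Sp_n$.
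\end{proof}

\section{The compatible system attached to a dense seed}\label{sec:systems}

We regard $\sigma$ as an element of $G_\Q$, and let $c\in G_\Q$ be a complex conjugation.

\begin{thm}\label{thm:transfer}
Let $\rho$ be a dense seed of rank $n$ for $\omega$, and let $\tau$ be $\sigma$ or $\sigma c$. There is a finite Galois extension $\Omega/\Q$ with the following property. If $\ell$ is unramified in $\Omega$ and has Frobenius class that of $\tau$, then $\omega$ lifts to a continuous homomorphism
\[\Theta_\ell:G_F\to\Aut(S_\ell)\]
whose image contains $S_\ell$. At a place $v\nmid\ell$ of $F$ unramified in $F'$, the group $\Theta_\ell(I_v)$ is trivial if $v\mid p$, and is isomorphic to the projective image of $\rho(I_v)$ otherwise.
\end{thm}

We shall use the following theorem of Larsen and Pink \cite[Theorem 0.5]{LP}, stated for type $C_{n/2}$. There is a representation $V$ of $\PGSp_n$ over $\Z$ with this property. Let $\ell\geq5$, and let $\Gamma\subset\PGSp_n(\overline\F_\ell)$ be a finite group such that every $\Gamma$-stable subspace of $V\otimes\overline\F_\ell$ is stable under the algebraic group. Then, after conjugation,
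\[\PSp_n(k')\subseteq\Gamma\subseteq\PGSp_n(k')\]
for some finite field $k'$.

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
We may discard finitely many $\ell$, by enlarging $\Omega$ so that they ramify. Write $\tau=\sigma c^\epsilon$ with $\epsilon\in\{0,1\}$, and $k=\F_{\ell^d}$. Frobenius elements are always taken at good places not above $p$. By purity their eigenvalues have all complex absolute values equal to $1$, so $c$ inverts them. Consequently, for a Frobenius element $x$, the number $b(x)$ is totally real. If $\nu(x)=1$, so are all coefficients of its characteristic polynomial. On totally real numbers $\tau$ acts as $\sigma$.

\smallskip
\emph{Step 1: two Frobenius elements.} Take $\Delta$ as in Lemma~\ref{lem:open}. For every $w$ in the Weyl group, $\Sp_n$ has an unramified maximal torus over $\Q_{p^d}$ on whose weights $\sigma^d$ acts by $w$. We use $w_1=(-1)^{d\epsilon}$, and $w_2$ equal to $(-1)^{d\epsilon}$ times a Coxeter element. In each of the two tori there are points $y$ arbitrarily near $1$ such that
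\begin{enumerate}[(a)]
\item distinct weights of $V$, and distinct weights of the standard representation, take distinct values at $y$;
\item $(\tr y)^2$ generates $\Q_{p^d}$.
\end{enumerate}
The conjugates of such points form an open subset of $\Sp_n(\Q_{p^d})$. By Lemma~\ref{lem:open} and Chebotarev's theorem, there are Frobenius elements $x_1,x_2\in\Delta$ whose images are of these two kinds. By the choice of $w_1$ and $w_2$, the automorphism $\tau^d$ fixes the eigenvalues of $\rho(x_1)$ and permutes those of $\rho(x_2)$ in a single $n$-cycle.

Let $\Omega$ contain these eigenvalues, the coefficient field of the compatible system, and the square roots of the values of $\nu$. Let $\lambda\mid\ell$ be a prime of $\Omega$ with arithmetic Frobenius $\tau$, and let $\rb$ be the semisimplified reduction of $\rho_\lambda$. Discarding finitely many $\ell$, we may assume that (a) remains true modulo $\lambda$, and that the $d$ conjugates $\tau^i(b(x_1)^2)$, $0\le i<d$, remain distinct.

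\smallskip
\emph{Step 2: the image is large.} The characteristic polynomials of Frobenius elements in $\Delta$ are fixed by $\tau^d$. So the semisimple representation $\rb|_\Delta$ can be defined over the finite field $k$. The matrix $\rb(x_2)$ has irreducible characteristic polynomial over $k$, while $\rb(x_1)$ has $n$ distinct eigenvalues in $k$. The two matrices therefore generate an irreducible group whose commutant is $k$, that is, an absolutely irreducible group. By (A2), $\rho_\lambda$ is symplectic. Its stable lattice is unique up to scaling, so $\rb$ takes values in $\GSp_n(\overline\F_\ell)$ and has multiplier $\nu$.

Let $T_i\subset\Sp_n$ be the maximal torus containing $\rb(x_i)$. The closed connected group generated by $T_1$ and $T_2$ is irreducible, so it is $\Sp_n$ by Lemma~\ref{lem:rank}. By (a), a subspace of $V\otimes\overline\F_\ell$ that is stable under $\rb(x_i)$ is stable under $T_i$. The theorem of Larsen and Pink thus applies to the projective image $\Gamma$ of $\rb$, and gives a field $k'$.

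On $\PGSp_n$ consider the function $t=\tr^2/\text{multiplier}$, and write $t(x)$ for $t(\rb(x))$. For $g\in G_F$ lifting $\gamma$, equation \eqref{eq:b} and Chebotarev's theorem give
\begin{equation}\label{eq:t}
t(gxg^{-1})=t(x)^{\ell^{d_0}}\qquad(x\in G_{F'}).
\end{equation}
Iterating $e$ times, we see that $t(x)\in k$. Moreover $t(x_1)$ generates $k$. On the other hand, $t$ takes values in $k'$ on $\PGSp_n(k')$, and on $\PSp_n(k')$ it takes every square of $k'$ as a value. Hence $k'=k$.

\smallskip
\emph{Step 3: field automorphisms.} The set of $x\in G_{F'}$ with $t(xy)=t(y)$ for all $y$ is a normal subgroup. Its image in $\Gamma$ does not contain $S_\ell$, so it is exactly the kernel of $G_{F'}\to\Gamma$. By \eqref{eq:t} this kernel is normal in $G_F$. Conjugation on the socle of $\Gamma$ now defines
\[\Theta_\ell:G_F\to\Aut(S_\ell),\]
extending the projectivisation of $\rb$. If $\Theta_\ell(g)$ has second coordinate $i\in\Z/d$, then $t(gxg^{-1})=t(x)^{\ell^i}$. Comparing with \eqref{eq:t} at $x_1$ gives $i=d_0$. So the second coordinate of $\Theta_\ell$ is $\alpha$.

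\smallskip
\emph{Step 4: the sign.} Let $\beta_\ell$ be the sign of $\Theta_\ell$. The lifts of $\gamma$ generate $G_F$, so it suffices to prove $\beta_\ell(g)=\beta(g)$ for such a lift $g$. Let $k_0=\F_{\ell^{d_0}}$, and let $\varphi$ be the $\ell^{d_0}$-power map. Write $\Theta_\ell(g)=y\varphi$ with $y\in\GSp_n(k)$.

The common kernel of $\alpha$, $\beta$ and $\beta_\ell$ maps onto the perfect group $S_\ell$. Multiplying $g$ by an element of this kernel, we may replace $y$ by any element with the same multiplier $\mu$. Take $y$ diagonal, with entries $z_i$ and $\mu/z_i$. Then
\[\tr Ny=\sum_i(Nz_i+N\mu/Nz_i)\]
is not constant as $Nz_1$ runs through $k_0^\times$. So we may assume that $t(g^e)\ne0$. By Chebotarev's theorem we may also assume that $g$ is a Frobenius element at a good place of $F$ not above $\ell$. Then $g^e$ is a Frobenius element of $F'$.

By \eqref{eq:norm}, $t(g^e)=(\tr Ny)^2/N\mu$ lies in $k_0^\times$, and it is a square there if and only if $\beta_\ell(g)=1$. The reduction of $b(g^e)$ is a square root of it. By \eqref{eq:b}, $\varphi$ multiplies this square root by $\beta(g)$. Hence $\beta_\ell(g)=\beta(g)$.

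The assertion about inertia follows from (A1), once we discard the finitely many $\ell$ that divide the order of some $\rho(I_v)$ with $v\nmid p$.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For fixed $\tau$, finitely many applications of Theorem~\ref{thm:transfer} can be combined by taking the compositum of the fields $\Omega$. We may also enlarge $\Omega$ by any given Galois number field.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal C$ be defined by an element $\tau_0\in\Gal(K/\Q)$. Shrinking $\mathcal C$, we may assume that $\sqrt{-1}\in K$. Choose $\epsilon\in\{0,1\}$ such that $\tau_0c^\epsilon$ fixes $\sqrt{-1}$. Choose a suitable prime $p$, in the sense of \S\ref{sub:CM}, and the embedding $\overline\Q\subset\Qp$, such that $p$ is unramified in $K$ and $\sigma|_K=\tau_0c^\epsilon$. Then $\tau=\sigma c^\epsilon$ restricts to $\tau_0$. Fix $r$ and $M$ as in \S\ref{sub:CM}. By Theorem~\ref{thm:transfer}, it suffices to construct for each subgroup $B\subseteq O_d$ a dense seed of rank $n$ for some $\omega:G_\Q\to O_d$ with image $B$.

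Write $B=B_1\times B_2$ with $B_1$ and $B_2$ cyclic. Choose primes $q_1,q_2$ that split completely in
\[\Q(\zeta_{4dm},\sqrt{-r},p^{1/2d},r^{1/2d}),\]
and such that $q_2$ also splits completely in $\Q(\zeta_{q_1},q_1^{1/2d})$. Let $\omega=(\beta,\alpha)$ be the product of surjections $(\Z/q_i)^\times\to B_i$. The places $\infty$, $p$ and $r$ split completely in the field cut out by $\omega$. The decomposition group at $q_i$ has image $B_i$.

We claim that $\beta$ lifts to $H^1(\Q_v,A)$ for every place $v$. At $\infty$ and $r$ it is trivial. At the other places different from $q_1$ and $q_2$, both $A$ and $\beta$ are unramified, and $\widehat\Z$ is free. The prime $q_i$ splits in $M$, so there we must lift $\omega$ along $A\rtimes\Z/d\to O_d$. Lift a generator of $B_i$; the lift has order dividing $dm$. Since $q_i\equiv1\bmod dm$, the largest abelian quotient of $G_{\Q_{q_i}}$ of exponent $dm$ is a free $\Z/dm$-module. This proves the claim.

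The module $A$ is unramified at $2$. Applying the first part of Lemma~\ref{lem:GW} to $A^2$, we see that $\beta$ lifts to a class $\kappa\in H^1(\Q,A)$. Choose a further prime $v_0\equiv1\bmod m$ that splits completely in $M$ and in the field cut out by $\omega$. At $p$ and $v_0$ the character $\beta$ is trivial. By the second part of the lemma, we can modify $\kappa$ by a class from $H^1(\Q,A^2)$ so that it becomes trivial at $p$ and satisfies $\kappa(I_{v_0})=A'$. Propositions~\ref{prop:CM} and~\ref{prop:rank} now give the required seed. The set $R$ consists of the primes at which one of these finitely many seeds, or one of the fields $F'$, ramifies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Choose $p\geq7$ in $\mathcal C$ and take $\tau=\sigma$. Apply Proposition~\ref{prop:Eis}, with $\beta=1$ for $\PSp_n$ and $\beta\neq1$ for $\PGSp_n$. Then apply Proposition~\ref{prop:rank} and Theorem~\ref{thm:transfer}. The homomorphism $\Theta_\ell$ has the required image. Away from $\ell$ it ramifies only at $q$, where the order of inertia divides $q-1$.
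\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:emb}]
Choose a suitable prime $p$ that splits completely in $K$, take $\tau=\sigma$, and fix $M$. There are finitely many outer actions $H\to O_d\wr\mathfrak S_k$, and they do not depend on $\ell$, so we may treat a single one. We must lift it to a homomorphism $G_\Q\to\Aut(S_\ell)\wr\mathfrak S_k$ that maps $G_K$ onto $S_\ell^k$.

Let $i$ run through representatives of the $H$-orbits on $\{1,\dots,k\}$. Let $F_i\subseteq K$ be the fixed field of the stabiliser of $i$. The outer action on the $i$-th factor is a homomorphism $\omega_i=(\beta_i,\alpha_i):G_{F_i}\to O_d$, which is trivial on $G_K$. Choose distinct primes $q_i\equiv1\bmod m$ that split completely in $KM$, and a place $v_i$ of $F_i$ above each $q_i$.

If $d$ is odd, then $m\equiv2\bmod4$ and $A=\{\pm1\}\times A'$, so $\beta_i$ itself defines a class in $H^1(F_i,A)$. If $d$ is even, then $\beta_i=1$ by hypothesis. Using Lemma~\ref{lem:GW}, add a class from $H^1(F_i,A')$ that maps $I_{v_i}$ onto $A'$ and is trivial at all other places above $p\prod_jq_j$. Propositions~\ref{prop:CM} and~\ref{prop:rank} and Theorem~\ref{thm:transfer} give lifts $\Theta_{i,\ell}$ of $\omega_i$ whose images contain $S_\ell$. Among the places above $\prod_jq_j$, the lift $\Theta_{i,\ell}$ ramifies exactly at $v_i$.

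Inducing the $\Theta_{i,\ell}$ to $G_\Q$ gives a lift of the outer action. Up to automorphisms of $S_\ell$, its $k$ components on $G_K$ are the conjugates of the $\Theta_{i,\ell}|_{G_K}$, one for each embedding of $F_i$ in $K$. The image of each component is a non-trivial normal subgroup of $S_\ell$, hence all of $S_\ell$. Above $\prod_jq_j$, the components ramify at pairwise disjoint non-empty sets of places of $K$, so their kernels are distinct. Since $S_\ell$ is simple and non-abelian, their product is surjective.
\end{proof}

\end{document}
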